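\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Contact structures of higher degree on Fano manifolds}
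\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A contact structure of odd degree $p$ is a twisted holomorphic $p$-form $\Gamma$ for which some product $\Gamma\wedge(d\Gamma)^m$, $m\geq 1$, is a nowhere vanishing form of top degree.

We show that a Fano manifold with such a structure is a contact manifold in the usual sense. Together with the recent classification of contact Fano manifolds, this determines all contact structures of higher degree on Fano manifolds. The proof rests on a version of Berger's holonomy theorem for jet bundles that requires no metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kasuya, Popovici and Ugarte \cite{KPU} have introduced a generalization of complex contact geometry in which the contact form has arbitrary odd degree $p$. Broder and Popovici \cite{BP} allow the form to take values in a line bundle, and the resulting structures exist on projective manifolds. This raises the problem of classifying the Fano manifolds that carry one.

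For $p=1$, this is the problem behind the LeBrun--Salamon conjecture. By \cite{KPSW,Dem}, a projective contact manifold is either Fano or a projectivized tangent bundle, and the Fano case has recently been settled \cite{OAI,HLW,Fu}. To our knowledge, no classification was available for any $p>1$. We give one for all $p$.

\subsection{Setup and statement of the main result}

All manifolds are complex and connected.

\begin{defn}\label{def:contact}
Let $p\geq 1$ be odd, let $m\geq 1$, and let $X$ be a manifold of dimension $n=(m+1)(p+1)-1$. A \emph{contact structure of degree $p$} on $X$ consists of a line bundle $L$ and a form $\Gamma\in H^0(X,\Omega^p_X\otimes L)$ such that
$$
\Gamma\wedge(d\Gamma)^m\in H^0(X,K_X\otimes L^{m+1})
$$
vanishes nowhere.
\end{defn}

The product is computed in local trivializations of $L$, and is well defined because $\Gamma\wedge\Gamma=0$. For $p=1$ we recover ordinary contact structures, and the term ``contact manifold'' will always refer to these. For $m=1$ we obtain the $p$-contact structures of \cite{KPU,BP}.

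There are two evident examples in dimension $n=(m+1)(p+1)-1$.
\begin{enumerate}
\item[(A)] If $\theta$ is an ordinary contact form with values in $M$, take $L=M^{(p+1)/2}$ and $\Gamma=\theta\wedge(d\theta)^{(p-1)/2}$.
\item[(B)] On $\P^n$, take $L=\O(p+1)$. Choose $\Phi\in\bigwedge^{p+1}(\C^{n+1})^\vee$ with $\Phi^{m+1}\neq 0$, and let $\Gamma$ be the contraction of $\Phi$ with the Euler vector field.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $X$ be a Fano manifold with a contact structure $(L,\Gamma)$ of degree $p$. Then
\begin{enumerate}
\item $X$ is a contact manifold,
\item if $X\cong\P^n$, then $(L,\Gamma)$ is of type \textup{(B)}, and
\item if $X\not\cong\P^n$ admits a K\"ahler--Einstein metric, then $(L,\Gamma)$ is of type \textup{(A)}.
\end{enumerate}
\end{thm}

No assumption is made on the Picard number. Recall that the adjoint variety of a simple Lie algebra $\mathfrak g$ is the closed orbit in $\P(\mathfrak g)$. The preprints \cite{OAI,HLW,Fu} prove that every contact Fano manifold is an adjoint variety. That result enters the present paper only in the following corollary.

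\begin{cor}\label{cor:classification}
A Fano manifold of dimension $n=(m+1)(p+1)-1$ carries a contact structure of degree $p$ if and only if it is an adjoint variety. Every such structure is of type \textup{(A)} or \textup{(B)}.
\end{cor}

\subsubsection{Reductions of the jet bundle}

Consider the extension
$$
0\to\O_X\to\A_X\to T_X\to 0
$$
with class $c_1(X)$. Up to a twist, $\A_X$ is dual to the first jet bundle of $K_X^{-1}$. We deduce Theorem~\ref{thm:main} from the following result.

\begin{thm}\label{thm:berger}
Let $X\not\cong\P^n$ be a Fano manifold of dimension $n$. Assume that the structure group of $\A_X$ reduces holomorphically to a connected reductive group $H\subset\GL_{n+1}(\C)$. Then the derived group of $H$ is $\SL_{n+1}(\C)$ or a conjugate of $\Sp_{n+1}(\C)$. In the second case, $X$ is a contact manifold.
\end{thm}

If $X$ is K\"ahler--Einstein, the cone over $X$ is Ricci-flat and Berger's list restricts its holonomy. This principle underlies the work of B\"ar \cite{Bar} and Moroianu \cite{Moro} on Killing spinors. Theorem~\ref{thm:berger} gives the same list for arbitrary Fano manifolds, whose tangent bundles need not even be semistable \cite{Kan}. The closest algebraic predecessor is the theorem of Hwang and Mok \cite{HM} on irreducible reductive reductions of the tangent bundle of a uniruled manifold.

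\subsubsection{Manifolds that are not Fano}

Theorem~\ref{thm:main} fails for every $p\geq 3$ if $-K_X$ is only nef and big, see Example~\ref{ex:join}. We do not classify the projective manifolds that occur in general, but we can identify the obstruction.

\begin{thm}\label{thm:projective}
Let $X$ be a projective manifold with a contact structure of degree $p$. Then $X$ is a contact manifold, or $\A_X$ becomes decomposable on a finite \'etale cover. If $X$ is rationally connected and $H^0(X,T_X)=0$, then $X$ is a contact manifold.
\end{thm}

\subsection{Outline of this paper}

Forms of higher degree have no pointwise normal form, and their stabilizers need be neither reductive nor of constant dimension. Following an idea of Bogomolov \cite{Bog}, we pass to a closed orbit and obtain a reductive reduction of $\A_X$. This is done in Section~\ref{sec:proofs}, where the results above are proved.

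The reductions are studied beforehand, using facts recalled in Section~\ref{sec:facts}. Section~\ref{sec:split} treats reducible groups. We show there that the first jet bundle of an ample line bundle decomposes only on projective space. Manifolds with trivial or projectively trivial jet bundles were studied in \cite{Som,DRS}. Section~\ref{sec:irred} treats irreducible groups, by restricting the jet bundle to rational curves.

\section{Known facts}\label{sec:facts}

\subsection{Jet bundles and homogeneous forms}\label{sec:jets}

Let $L$ be a line bundle on a manifold $X$ of dimension $n$, and let $\pi:Y_L\to X$ be the complement of the zero section in $L^\vee$. The group $\C^*$ acts on $Y_L$ by scaling, with Euler vector field $\eps$. Sections of $L$ are functions on $Y_L$ that are homogeneous of degree one. The invariant vector fields on $Y_L$ form a vector bundle $\A_L$ on $X$, with $\pi^*\A_L=T_{Y_L}$, and there is an exact sequence
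\begin{equation}\label{eq:atiyah}
0\to\O_X\xrightarrow{\ \eps\ }\A_L\to T_X\to 0.
\end{equation}

\begin{fact}[{\cite{Ati}, see also \cite[App.~A]{Keb}}]\label{fact:atiyah}
We have $\A_L\cong\Jet^1(L)^\vee\otimes L$. The class of \eqref{eq:atiyah} in $H^1(X,\Omega^1_X)$ is $c_1(L)$, up to a universal non-zero factor.
\end{fact}

For $k\geq 1$, the \'etale map $Y_L\to Y_{L^k}$ identifies $\A_L$ with $\A_{L^k}$ and rescales the Euler field. We can therefore write $\A_X=\A_L$ whenever a positive power of $L$ is $K_X^{-1}$. For a submanifold $X'\subset X$, the bundle $\A_{L|_{X'}}$ is the preimage of $T_{X'}$ in $\A_L|_{X'}$. On $\P^n$, we have $\A_L\cong\O(1)^{\oplus n+1}$ if $L$ is non-trivial, and $\A_L\cong\O\oplus T_{\P^n}$ otherwise.

Sections of $\bigwedge^q\A_L^\vee\otimes L$ are the $q$-forms on $Y_L$ that are homogeneous of degree one. Those annihilated by contraction with $\eps$ are the sections of $\Omega^q_X\otimes L$. For $p=1$, the next statement is the usual symplectization, see \cite{LeB}.

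\begin{fact}\label{fact:cone}
Let $p$, $m$, $n$ be as in Definition~\ref{def:contact}. Regard $\Gamma\in H^0(X,\Omega_X^p\otimes L)$ as a form on $Y_L$, and let
$$
\Phi\in H^0\bigl(X,\textstyle\bigwedge^{p+1}\A_L^\vee\otimes L\bigr)
$$
be its exterior derivative. Then $\iota_\eps\Phi=\Gamma$. Moreover, $(L,\Gamma)$ is a contact structure of degree $p$ if and only if $\Phi^{m+1}$ vanishes nowhere.
\end{fact}

\begin{proof}
Write locally $\Gamma=t\gamma$, where $t$ is a fiber coordinate and $\gamma$ is a form on $X$. Then $\Phi=dt\wedge\gamma+t\,d\gamma$ and $\Phi^{m+1}=(m+1)\,t^m\,dt\wedge\gamma\wedge(d\gamma)^m$.
\end{proof}

\begin{fact}\label{fact:eigen}
An endomorphism of an indecomposable vector bundle on a compact manifold has only one eigenvalue.
\end{fact}

\begin{proof}
The characteristic polynomial is constant, and the generalized eigenspaces decompose the bundle.
\end{proof}

\subsection{Algebraic groups}

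\begin{fact}[{\cite[Ch.~III]{Luna}}]\label{fact:luna}
Let a reductive group $G$ act on an affine variety $Z$ with $\C[Z]^G=\C$. Then $Z$ contains a unique closed orbit $G/H$, the group $H$ is reductive, and there exists an equivariant morphism $Z\to G/H$.
\end{fact}

For a Lie algebra $\mathfrak s\subset\mathfrak{gl}(V)$, consider the map
\begin{equation}\label{eq:spencer}
\delta:V^\vee\otimes\mathfrak s\to\textstyle\bigwedge^2V^\vee\otimes V,
\qquad (\delta a)(u,v)=a(u)v-a(v)u.
\end{equation}
Its kernel is the first prolongation of $\mathfrak s$. The irreducible complex linear Lie algebras with non-zero first prolongation were classified by Cartan and by Kobayashi and Nagano. Apart from $\mathfrak{sl}(V)$ and $\mathfrak{sp}(V)$, all of them contain the scalars.

\begin{fact}[{\cite{KN}}]\label{fact:cartan}
Let $\mathfrak s\subset\mathfrak{gl}(V)$ be semisimple and irreducible. If $\delta$ is not injective, then $\mathfrak s=\mathfrak{sl}(V)$, or $\mathfrak s=\mathfrak{sp}(V)$ for a symplectic form on $V$.
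\end{fact}

\begin{fact}[{\cite{BB}, see also \cite{ORSW}}]\label{fact:BB}
Let $\C^*$ act non-trivially on a projective manifold $X$, with a lift to an ample line bundle $L$. Exactly one component of the fixed locus has only positive normal weights, and exactly one has only negative normal weights. They are called the source and the sink.
\begin{enumerate}
\item The weights of $L$ at the source and at the sink are different, and its weight at any other fixed component lies strictly between them.
\item If all normal weights of the source equal $1$, then the open set of points that flow to the source is equivariantly isomorphic to the total space of its normal bundle. The analogous statement holds for the sink.
\end{enumerate}
\end{fact}

\subsection{Rational curves and metrics}

\begin{fact}[{\cite{Mori}, \cite[Thm.~V.3.2]{Kol}}]\label{fact:mori}
Let $X$ be a projective manifold that contains a rational curve. If $f^*T_X$ is ample for every non-constant $f:\P^1\to X$, then $X$ is a projective space.
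\end{fact}

Fano manifolds contain rational curves and are simply connected \cite{Kol}. In particular, their Picard groups are torsion-free. The next fact is needed only for Theorem~\ref{thm:projective}.

\begin{fact}[{\cite{Dem}, compare \cite{BP}}]\label{fact:demailly}
If a projective manifold $X$ carries a contact structure of degree $p$, then $K_X$ is not pseudo-effective. In particular, $X$ contains a rational curve.
\end{fact}

\begin{proof}
Otherwise $L^\vee$ is pseudo-effective. Let $\varphi$ be a local plurisubharmonic weight of a singular metric on $L^\vee$. The proof of the Main Theorem of \cite{Dem} shows that every holomorphic $L$-valued form satisfies $d\Gamma=\partial\varphi\wedge\Gamma$. Hence $\Gamma\wedge d\Gamma=0$, a contradiction. The last assertion follows from the cone theorem.
\end{proof}

\begin{fact}[{\cite{Tian}, \cite[Ch.~III]{Kob}}]\label{fact:tian}
If $X$ is a K\"ahler--Einstein Fano manifold, then $\A_X$ admits a Hermitian--Einstein metric. On a compact K\"ahler manifold, every holomorphic section of a Hermitian--Einstein bundle of slope zero is parallel.
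\end{fact}

\section{Jet bundles that decompose}\label{sec:split}

The manifolds in this section are not assumed to be Fano.

\begin{thm}\label{thm:split}
Let $L$ be an ample line bundle on a projective manifold $X$ of dimension $n\geq 1$. If $\A_L$ is the direct sum of two non-zero subbundles, then $X\cong\P^n$.
\end{thm}

A decomposition of $\A_L$ decomposes the Euler field into two vector fields. We will see that they give a $\C^*$-action with only two fixed components. The geometry of such actions, which we use in Step~4, is studied in general in \cite{ORSW}.

\subsection{The components of the Euler field}

The following lemma is a variant of an argument used by Beauville \cite{Bea} for split tangent bundles.

\begin{lem}\label{lem:zeros}
Let $L$ be ample on a projective manifold $X$ of dimension $n\geq 0$. Suppose that $\A_L=\A_1\oplus\A_2$, and write $\eps=\eps_1+\eps_2$ accordingly. If $\eps_2$ vanishes nowhere, then $\A_1=0$.
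\end{lem}

\begin{proof}
On a suitable open cover, choose sections $\lambda_i$ of $\A_L^\vee$ that vanish on $\A_1$ and satisfy $\lambda_i(\eps_2)=1$. These are local splittings of \eqref{eq:atiyah}. By Fact~\ref{fact:atiyah}, the cocycle $\lambda_i-\lambda_j$ represents a non-zero multiple of $c_1(L)$. It takes values in the subbundle
$$
\mathcal B:=\ker(\eps_2:\A_2^\vee\to\O_X)\subset\Omega^1_X .
$$
The non-zero class $c_1(L)^n$ thus comes from $H^n(X,\bigwedge^n\mathcal B)$. It follows that $\rank\mathcal B\geq n$, and so $\rank\A_2=n+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

\subsubsection*{Step 1: Setup}

Let $G$ be the group of automorphisms of $Y_L$ that commute with scaling. Since $L$ is ample, $G$ is a linear algebraic group. Its Lie algebra is $H^0(X,\A_L)$. Fix a maximal torus $T\subset G$; it contains the scalings.

We first make the decomposition $T$-invariant. The torus acts on the finite-dimensional algebra $B=\End(\A_L)$. As $B$ has an idempotent other than $0$ and $1$, the product of matrix algebras $B/\rad B$ is different from $\C$. The torus acts on each factor through a diagonalizable subgroup of the projective linear group, and therefore fixes a non-trivial idempotent of $B/\rad B$. The map $B^T\to(B/\rad B)^T$ is surjective with nilpotent kernel, so this idempotent lifts to $B^T$. We obtain a $T$-invariant decomposition
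$$
\A_L=\A_1\oplus\A_2,\qquad r_i:=\rank\A_i\geq 1,\qquad \eps=\eps_1+\eps_2 .
$$
By Lemma~\ref{lem:zeros}, both $\eps_1$ and $\eps_2$ have zeros.

The section $\eps_1$ is $T$-invariant, and the connected centralizer of $T$ is the product of $T$ with a unipotent group. Hence the Jordan decomposition of $\eps_1$ in $\Lie G$ reads
$$
\eps_1=\sigma+\nu,
$$
where $\sigma\in\Lie T$ and where $\nu$ is nilpotent and $T$-invariant. The Jordan decomposition of $\eps_2$ is then $(\eps-\sigma)-\nu$.

\subsubsection*{Step 2: The fixed locus}

\begin{claim}\label{claim:two}
A multiple of $\sigma$ generates a $\C^*$-action on $X$ with exactly two fixed components, $F_1$ and $F_2$. They can be numbered so that the zeros of $\eps_i$ lie in $F_i$.
\end{claim}

\begin{proof}
Let $S\subset T$ be the smallest subtorus whose Lie algebra contains $\sigma$ and $\eps$. For each component $F$ of $X^S$, the torus $S$ acts on the fibers of $Y_L$ over $F$ through a character $\mu_F$. The unipotent group generated by $\nu$ preserves $F$. It fixes a point $x\in F$ by Borel's theorem, and acts trivially on the fiber over $x$. In the vector space $\A_L|_x$ we therefore have
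$$
\eps_1(x)=\sigma(x)=\mu_F(\sigma)\bigl(\eps_1(x)+\eps_2(x)\bigr).
$$
Since $\eps(x)\neq 0$, a comparison of components gives $\mu_F(\sigma)\in\{0,1\}$.

Conversely, suppose that $\eps_1(x)=0$. Then $\eps_1$ lies in the Lie algebra of the stabilizer of a point of $Y_L$ over $x$, and so does its semisimple part $\sigma$. Hence $x$ lies in a component $F$ with $\mu_F(\sigma)=0$. In the same way, every zero of $\eps_2$ lies in a component with $\mu_F(\sigma)=1$. In particular, both values occur.

The $\mu_F$ span the rational character space of $S$. Indeed, suppose that a one-parameter subgroup of $S$ is annihilated by all of them. Each of its fixed components contains an $S$-fixed point, so it has weight zero on $L$ along each. By Fact~\ref{fact:BB}(1) it acts trivially on $X$, hence also on $Y_L$.

Since all $\mu_F(\sigma)$ are rational, a positive multiple of $\sigma$ generates a one-parameter subgroup of $S$. Its fixed locus is $X^S$, and $L$ has exactly two different weights there. By Fact~\ref{fact:BB}(1), the source and the sink are the only fixed components.
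\end{proof}

Elements of this one-parameter subgroup that act trivially on $X$ are scalings, and so act trivially on $\A_L$. After dividing by them, we have an effective $\C^*$-action on $X$ that lifts to $\A_1$ and $\A_2$ and preserves $\eps_1$ and $\eps_2$. Inverting the action if necessary, we assume that $F_1$ is the source.

\subsubsection*{Step 3: The weights}

\begin{claim}\label{claim:weights}
The component $F_i$ has codimension $r_i$. All weights of $\A_1$ equal $1$ along $F_1$ and $0$ along $F_2$. All weights of $\A_2$ equal $0$ along $F_1$ and $-1$ along $F_2$.
\end{claim}

\begin{proof}
The weight zero part of $\A_L|_{F_1}$ is $\A_{L|_{F_1}}$. It is the direct sum of the weight zero parts of $\A_1|_{F_1}$ and $\A_2|_{F_1}$. The section $\eps_2$ has no zero on $F_1$, so Lemma~\ref{lem:zeros}, applied to $F_1$, shows that the weight zero does not occur in $\A_1|_{F_1}$.

This has two consequences. First, $\A_1|_{F_1}$ injects into the normal bundle $N_{F_1/X}$, which is the sum of the non-zero weight spaces of $\A_L|_{F_1}$. Second, the invariant section $\eps_1$ vanishes along $F_1$. By Claim~\ref{claim:two}, $F_1$ is then the zero set of a section of $\A_1$, and has codimension at most $r_1$. Thus $\A_1|_{F_1}\cong N_{F_1/X}$, and $\A_2|_{F_1}$ has weight zero. By symmetry, $\A_2|_{F_2}\cong N_{F_2/X}$, and $\A_1|_{F_2}$ has weight zero.

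Suppose now that a weight $a\geq 2$ occurs in $N_{F_1/X}$. Let $\Delta\subset\C^*$ be the group of $a$-th roots of unity, and let $X'$ be the component of $X^\Delta$ that contains $F_1$. It contains a non-trivial orbit, whose closure meets $F_2$. Along $F_2$, the group $\Delta$ acts trivially on $\A_1$. Because $X'$ is connected, $\Delta$ acts trivially on all of $\A_1|_{X'}$, and in particular on $N_{F_1/X}$. Then $X'=X$, which contradicts effectivity. The same argument applies to $F_2$.
\end{proof}

\subsubsection*{Step 4: Conclusion}

Set $X^\circ=X\setminus(F_1\cup F_2)$. By Fact~\ref{fact:BB}(2) and Claim~\ref{claim:weights}, the sets $X\setminus F_2$ and $X\setminus F_1$ are the total spaces of $N_{F_1/X}$ and $N_{F_2/X}$, with $\C^*$ acting by scaling and inverse scaling, respectively. The quotient $Q=X^\circ/\C^*$ is therefore a projective manifold of dimension $n-1$, and it has the structure of a $\P^{r_i-1}$-bundle $q_i:Q\to F_i$ for $i=1,2$. The blow-up $\widetilde X$ of $X$ along $F_1\cup F_2$ is the $\P^1$-bundle over $Q$ associated with $X^\circ\to Q$. Its fibers map isomorphically onto the orbit closures in $X$.

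Let $C\cong\P^1$ be an orbit closure. An equivariant vector bundle on $C$ is a sum of equivariant line bundles, and the degree of such a line bundle is its weight at the source minus its weight at the sink. Claim~\ref{claim:weights} thus gives $\A_L|_C\cong\O(1)^{\oplus n+1}$. Dividing by the subbundle $\A_{L|_C}\cong\O(1)^{\oplus 2}$, we find
$$
N_{C/X}\cong\O(1)^{\oplus n-1}.
$$

Now consider $q=(q_1,q_2):Q\to F_1\times F_2$. A non-zero tangent vector of $Q$ at $[C]$ gives a non-zero section of $N_{C/X}$. If the vector were in the kernel of $dq$, this section would vanish at both fixed points of $C$, which is impossible. Since
$$
\dim F_1+\dim F_2=2n-r_1-r_2=n-1,
$$
the morphism $q$ is \'etale. Each fiber $\P^{r_1-1}$ of $q_1$ is therefore an \'etale cover of $F_2$, and the degree is one because $\chi(\O_{\P^{r_1-1}})=1$. It follows that $q$ is an isomorphism,
$$
Q\cong F_1\times F_2\cong\P^{r_2-1}\times\P^{r_1-1}.
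$$

The principal bundle $X^\circ\to Q$ restricts to the tautological $\C^*$-bundle on the fibers of $q_1$, and to its inverse on the fibers of $q_2$. These restrictions determine it, and so they determine $\widetilde X$. The morphism $\widetilde X\to X$ contracts the two distinguished sections along $q_1$ and $q_2$, and is an isomorphism elsewhere.

The same description holds for $\P^n=\P(\C^{r_2}\oplus\C^{r_1})$ with the action $t\cdot[u:v]=[u:tv]$. Thus $X$ and $\P^n$ are images of $\widetilde X$ under birational morphisms with the same fibers. Both are normal, so $X\cong\P^n$. \qed

\section{Jet bundles with irreducible structure group}\label{sec:irred}

We now consider the indecomposable case.

\begin{thm}\label{thm:irred}
Let $X$ be a projective manifold of dimension $n$ that contains a rational curve. Assume that $\A_X$ is indecomposable, and that its structure group reduces to a connected reductive group $H\subset\GL_{n+1}(\C)$ that does not contain $\SL_{n+1}(\C)$. Then the derived group of $H$ is conjugate to $\Sp_{n+1}(\C)$, and $X$ is a contact manifold.
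\end{thm}

\subsection{Invariant connections}

\begin{prop}\label{prop:connection}
Let $X$ be a projective manifold that contains a rational curve, and let $L$ be a line bundle such that $\A_L$ is indecomposable. Then $T_{Y_L}$ has no holomorphic connection that is invariant under scaling.
\end{prop}

\begin{proof}
We begin with a remark on an arbitrary vector bundle $\mathcal E$ and an invariant connection $\nabla$ on $\pi^*\mathcal E$. The operator $\nabla_\eps$ preserves invariant sections. As $\eps$ annihilates functions on the base, $\nabla_\eps$ is an endomorphism of $\mathcal E$.

If $\mathcal E$ has rank one, this endomorphism is a constant $c$. In local frames of $\mathcal E$, the connection forms are then $c\,dt_i/t_i+\alpha_i$, where the $t_i$ are fiber coordinates and the $\alpha_i$ are forms on the base. If $g_{ij}$ and $h_{ij}$ denote the transition functions of $\mathcal E$ and $L$, it follows that $d\log g_{ij}-c\,d\log h_{ij}$ is a coboundary. Hence
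\begin{equation}\label{eq:degree}
c_1(\mathcal E)=c\cdot c_1(L).
\end{equation}

Now suppose that $\nabla$ is an invariant connection on $T_{Y_L}=\pi^*\A_L$. By Fact~\ref{fact:eigen}, the endomorphism $R=\nabla_\eps$ of $\A_L$ has a single eigenvalue $c$. Let $f:\P^1\to X$ be non-constant, and write
$$
f^*\A_L=\bigoplus_a\mathcal E_a,\qquad \mathcal E_a=\O(a)^{\oplus k_a}.
$$
Pull $\nabla$ back to $Y_{f^*L}$. Restricting and projecting to a summand, we obtain an invariant connection on $\pi^*\mathcal E_a$. The associated endomorphism is the diagonal block of $f^*R$ that belongs to $\mathcal E_a$. Since $f^*R$ is block triangular, this block has trace $k_ac$. Equation~\eqref{eq:degree}, applied to $\det\mathcal E_a$ on $\P^1$, yields
$$
a\,k_a=c\,k_a\deg f^*L .
$$
Only one value of $a$ can therefore occur, so that $f^*\A_L\cong\O(a)^{\oplus n+1}$.

The section $\eps$ shows that $a\geq 0$. If $a=0$, then the quotient $f^*T_X$ is trivial, which is impossible because $df:\O(2)\to f^*T_X$ is non-zero. Hence $a>0$, and $f^*T_X$ is ample. Fact~\ref{fact:mori} gives $X\cong\P^n$. But on $\P^n$ every $\A_L$ is decomposable, a contradiction.
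\end{proof}

\subsection{Proof of Theorem~\ref{thm:irred}}

\subsubsection*{Step 1: Setup}

Write $V=\C^{n+1}$. We may add the scalars to $H$ without changing its derived group $S$. Since $H$ is reductive and $\A_X$ is indecomposable, $V$ is irreducible. Thus $H=\C^*\cdot S$, and $\mathfrak s=\Lie S$ is semisimple and irreducible.

\subsubsection*{Step 2: The group}

We show that the map $\delta$ of \eqref{eq:spencer} is not injective. Assume the contrary. We will contradict Proposition~\ref{prop:connection} by the classical method of normalizing the torsion.

Let $Y=Y_{K_X^{-1}}$ be the complement of the zero section in $K_X$. The exterior derivative $\Omega$ of the tautological $n$-form is a holomorphic volume form on $Y$, homogeneous of degree one. The bundle $T_Y=\pi^*\A_X$ has an $H$-structure that is invariant under scaling.

Call a local holomorphic connection on $T_Y$ \emph{adapted} if it preserves the $H$-structure and the form $\Omega$. Adapted connections exist locally: rescale a local $H$-frame to have volume one, and declare it parallel. They form an affine space under the $1$-forms with values in the bundle associated with $\Lie H\cap\mathfrak{sl}(V)=\mathfrak s$. Adding such a form $a$ changes the torsion by $\delta a$.

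As $H$ is reductive, we can choose an $H$-invariant complement $W\subset\bigwedge^2V^\vee\otimes V$ to the image of $\delta$. Since $\delta$ is injective, there is locally exactly one adapted connection whose torsion lies in the subbundle associated with $W$. These connections glue to a holomorphic connection on $T_Y$. Scaling preserves the $H$-structure and multiplies $\Omega$ by a constant, so by uniqueness it preserves the connection. This contradicts Proposition~\ref{prop:connection}.

Since $S\neq\SL(V)$, Fact~\ref{fact:cartan} now shows that $S=\Sp(V)$.

\subsubsection*{Step 3: The contact form}

By Step~2, there exist a line bundle $M$ and an everywhere non-degenerate pairing
$$
\omega:\textstyle\bigwedge^2\A_X\to M .
$$
Its top power gives $M^{(n+1)/2}\cong\det\A_X=K_X^{-1}$. We can thus identify $\A_X$ with $\A_M$, and regard $\omega$ as a $2$-form on $Y_M$ that is homogeneous of degree one. We do not know that $\omega$ is closed, and we replace it as follows. Set
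$$
\theta:=\iota_\eps\omega\in H^0(X,\Omega^1_X\otimes M),
$$
and let $\omega'$ be the exterior derivative of $\theta$ on $Y_M$. Define an endomorphism $R$ of $\A_X$ by $\omega'(u,v)=\omega(Ru,v)$. Fact~\ref{fact:cone} gives $\iota_\eps\omega'=\theta=\iota_\eps\omega$, so that $R\eps=\eps$. By Fact~\ref{fact:eigen}, the only eigenvalue of $R$ is $1$. Hence $\omega'$ is everywhere non-degenerate, and $\theta$ is a contact form by Fact~\ref{fact:cone}. \qed

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:berger}}

By Theorem~\ref{thm:split}, the bundle $\A_X$ is indecomposable. Since $X$ contains a rational curve, Theorem~\ref{thm:irred} applies unless $H$ contains $\SL_{n+1}(\C)$. \qed

\subsection{Reduction of the structure group}

\begin{lem}\label{lem:reduction}
If a projective manifold $X$ carries a contact structure $(L,\Gamma)$ of degree $p$, then the structure group of $\A_X$ reduces to a reductive group $H\subset\GL_{n+1}(\C)$ that contains the scalars and does not contain $\SL_{n+1}(\C)$.
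\end{lem}

\begin{proof}
We have $L^{m+1}\cong K_X^{-1}$, so $\A_X=\A_L$. Set $V=\C^{n+1}$ and $G=\GL(V)$, and let $\mathcal P\to X$ be the frame bundle of $\A_X$. In the projective space of lines in $\bigwedge^{p+1}V^\vee$, the set
$$
U=\{[\phi]\mid\phi^{m+1}\neq 0\}
$$
is the complement of a $G$-invariant hypersurface, and hence an affine $G$-variety. Expressing the form $\Phi$ of Fact~\ref{fact:cone} in a frame defines an equivariant morphism $\mathcal P\to U$. Let $Z\subset U$ be the closure of its image.

An invariant regular function on $Z$ gives a regular function on $X=\mathcal P/G$, and is therefore constant. Fact~\ref{fact:luna} yields an equivariant morphism
$$
\mathcal P\to Z\to G/H,
$$
where $H$ is reductive and is the stabilizer of a point $[\phi_0]\in U$. The preimage of the base point is a reduction of $\mathcal P$ to $H$. The scalars fix $[\phi_0]$. The group $\SL(V)$ does not, because $0<p+1<\dim V$.
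\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection*{Assertion (1)}

Since $X$ is simply connected, the reduction of Lemma~\ref{lem:reduction} reduces further to the identity component of $H$. By Theorem~\ref{thm:berger}, either $X$ is a contact manifold or $X\cong\P^n$. As $n$ is odd, $\P^n$ is a contact manifold, too.

\subsubsection*{Assertion (2)}

Here $L=\O(p+1)$ and $\A_X\cong\O(1)^{\oplus n+1}$, so that $\bigwedge^{p+1}\A_X^\vee\otimes L$ is the trivial bundle with fiber $\bigwedge^{p+1}(\C^{n+1})^\vee$. The form $\Phi$ therefore has constant coefficients, and the assertion follows from Fact~\ref{fact:cone}.

\subsubsection*{Assertion (3)}

By (1), there is a contact form $\theta$ with values in a line bundle $M$. Let $\omega\in H^0(X,\bigwedge^2\A_X^\vee\otimes M)$ be its exterior derivative on $Y_M$, and set $j=(p+1)/2$. We have
$$
L^{m+1}\cong K_X^{-1}\cong M^{j(m+1)}.
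$$
As $\Pic(X)$ is torsion-free, $L\cong M^j$.

Equip $\A_X$ with the Hermitian--Einstein metric of Fact~\ref{fact:tian}, and give $M$ and $L$ the metrics induced from $\det\A_X$. The bundles $\bigwedge^2\A_X^\vee\otimes M$ and $\bigwedge^{p+1}\A_X^\vee\otimes L$ are then Hermitian--Einstein of slope zero. Hence $\omega$ and $\Phi$ are parallel.

Fix $x\in X$, and let $H$ be the Zariski closure of the holonomy group of the Chern connection of $\A_X$ at $x$. It is reductive because the holonomy is unitary, and connected because $X$ is simply connected. Parallel transport defines a reduction of $\A_X$ to $H$. This reduction is holomorphic, since the horizontal spaces of the Chern connection are complex subspaces.

The derived group of $H$ fixes $\omega_x$ and $\Phi_x$. Since $n+1\geq 4$, it is not the special linear group, so Theorem~\ref{thm:berger} shows that it is the symplectic group of $\omega_x$. The only alternating $2j$-forms invariant under this group are the multiples of $\omega_x^j$. Both $\Phi$ and $\omega^j$ are parallel, so $\Phi$ is a non-zero constant multiple of $\omega^j$ on all of $X$. Contracting with the Euler field and rescaling $\theta$, we obtain $\Gamma=\theta\wedge(d\theta)^{j-1}$. \qed

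\subsection{Proof of Corollary~\ref{cor:classification}}

Adjoint varieties are contact manifolds, and so carry structures of type (A). Conversely, a Fano manifold with a contact structure of degree $p$ is a contact manifold by Theorem~\ref{thm:main}(1), and hence an adjoint variety by \cite{OAI,HLW,Fu}. Being rational homogeneous, it admits a K\"ahler--Einstein metric. Parts (2) and (3) of Theorem~\ref{thm:main} now describe the structure. \qed

\subsection{Proof of Theorem~\ref{thm:projective}}

Take the reduction to $H$ given by Lemma~\ref{lem:reduction}. On a connected finite \'etale cover $X'\to X$, it reduces to the identity component $H^\circ$. By Fact~\ref{fact:demailly}, $X'$ contains a rational curve.

Suppose that $\A_{X'}$ is indecomposable. By Theorem~\ref{thm:irred}, $H^\circ$ is then conjugate to $\C^*\cdot\Sp_{n+1}(\C)$. This group is its own normalizer, so $H=H^\circ$. Since $\A_X$ is also indecomposable, Theorem~\ref{thm:irred} applies to $X$ itself and proves the first assertion.

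Now let $X$ be rationally connected with $H^0(X,T_X)=0$. Then $X$ is simply connected, and it suffices to exclude a non-trivial decomposition $\A_X=\A_1\oplus\A_2$. Since $H^0(X,\A_X)=\C\eps$, we may assume that $\eps$ is a section of $\A_1$. This gives
$$
T_X=T_1\oplus T_2,\qquad T_1=\A_1/\O_X,\qquad T_2\cong\A_2\neq 0 .
$$
As in the proof of Lemma~\ref{lem:zeros}, the class $c_1(X)$ lies in the summand $H^1(X,T_1^\vee)$ of $H^1(X,\Omega^1_X)$. On the other hand, for any decomposition of the tangent bundle, $c_1(T_i)$ lies in $H^1(X,T_i^\vee)$, see \cite{Bea}. Thus $c_1(T_2)=0$. This is impossible, because $T_2$ is ample on a very free rational curve. \qed

\medskip

We finally show that the second alternative of Theorem~\ref{thm:projective} cannot be omitted.

\begin{example}\label{ex:join}
Let $p\geq 3$ be odd, and let $B_0,\dots,B_m$ be projective manifolds of dimension $p$. Let $X$ be the bundle of lines in $K_{B_0}\oplus\dots\oplus K_{B_m}$ over $B_0\times\dots\times B_m$, and let $L$ be the dual of the tautological subbundle. Then $Y_L$ is the product of the total spaces of the $K_{B_i}$, with the zero section removed.

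The canonical volume forms $\Omega_i$ of these total spaces are closed and homogeneous of degree one. Their sum $\Phi$ satisfies
$$
\Phi=d\,\iota_\eps\Phi\qquad\text{and}\qquad\Phi^{m+1}=(m+1)!\;\Omega_0\wedge\dots\wedge\Omega_m .
$$
By Fact~\ref{fact:cone}, the form $\iota_\eps\Phi$ is a contact structure of degree $p$ on $X$. If the $B_i$ are Fano, then $K_X^{-1}=L^{m+1}$ is nef and big.

On a contact manifold, the canonical class is divisible by $(n+1)/2=(m+1)(p+1)/2$. A line in a fiber of $X$ has anticanonical degree $m+1$, so $X$ is not a contact manifold.
\end{example}

\end{document}
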